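\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title{Torsion in instanton Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cheng, Li and Wang recently found torsion in knot Floer homology, and pointed out that none is known in its gauge-theoretic counterpart, reduced singular instanton homology. For every sufficiently large prime $p$, we show that there is a knot in the three-sphere whose reduced singular instanton homology has $p$-torsion, and an integer homology sphere whose instanton Floer homology has $p$-torsion. The examples come from Heegaard diagrams in which each two-handle map is governed by a single polygon.
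\end{abstract}

\maketitle

\section{Introduction}

In \cite{Floer}, Floer associated to an integer homology three-sphere $Y$ a finitely generated abelian group $I_*(Y)$, whose differential counts instantons on $\mathbb{R}\times Y$. Kronheimer and Mrowka \cite{KMunknot} later defined a similar group $I^\natural(K)$ for a knot $K\subset S^3$, called reduced singular instanton homology, and used it to prove that Khovanov homology detects the unknot. With complex coefficients, $I^\natural(K)$ is a special case of their sutured instanton homology \cite{KM}. They conjectured that the latter agrees with sutured Heegaard Floer homology; see \cite{BLY}, \cite{BLSY} and the recent preprint \cite{Iso}.

Much less is understood over the integers. Two-torsion appears in the instanton homology of connected sums, cf.\ \cite{Fukaya}, and in the framed instanton homology of many surgeries \cite{LiYe}. On the Heegaard Floer side, Cheng, Li and Wang \cite{CLW} have produced torsion of every order, by finding simplicial chain complexes inside grid complexes. They observe that no torsion has been identified in $I^\natural(K)$, and raise the question of finding some. An isomorphism with Heegaard Floer homology over $\C$ cannot answer this question. We are also not aware of any example of odd torsion in $I_*(Y)$.

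In this paper we prove that for every sufficiently large prime $p$ there is a knot $K\subset S^3$ such that both
$$I^\natural(K)\qquad\text{and}\qquad I_*\bigl(S^3_{+1}(K\# T_{2,3})\bigr)$$
contain elements of order $p$. This is Theorem~\ref{thm:main}. The proof does not use any comparison with Heegaard Floer homology.

Our starting point is an idea of Lipshitz, Manolescu and Wang \cite{LMW}, which extends work of Sarkar and Wang \cite{SW}. If a two-handle addition is drawn on a triple Heegaard diagram whose unpunctured regions are simple polygons, then the rank of the induced map can be read off from the polygons. In \cite{LMW} the cobordism is given and the diagram is adjusted. We choose the polygons first, one for each vertex of a graph, and glue them along their corners according to the edges. We then show that the ranks of the \emph{instanton} two-handle maps can be read off from such a diagram as well. For this we cut the manifolds into balls, in the manner of Baldwin, Li and Ye \cite{BLY}. In one simultaneous eigenspace of the $\mu$-operators, the two-handle maps are the face maps of a simplicial complex, and Floer's exact triangle forces the homology of that complex to appear. (Simplicial complexes are the source of torsion in \cite{CLW} too.) Finally, we use excision to move the torsion into a knot complement.

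The argument says nothing about small primes. The eigenvalues of the operator attached to a surface of genus $g$ stay distinct modulo $p$ only if $p$ is large compared with $g$. We succeed because $p$-torsion can be produced with $g=O(\log^2p)$. We also remark that, for given $p$, we find $K$ in a finite list of candidates, and that we do not treat the particular knots of \cite{CLW}.

Here is the plan of the paper. Section~\ref{sec:instantons} collects the facts about instanton homology that we need, and shows that excision holds modulo large primes. In Section~\ref{sec:diagrams} we build the diagrams and compute their two-handle maps. In Section~\ref{sec:torsion} we extract the torsion and pass to knots. Section~\ref{sec:example} illustrates the construction in the smallest case.

\section{Instanton homology modulo a large prime}
\label{sec:instantons}

Sutured instanton theory is normally developed over $\C$. In this section we isolate the small part of it that we will need over $\F_p$.

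\subsection{Preliminaries}\label{sec:prelim}

Let $Y$ be a closed, connected, oriented three-manifold, and let $w\subset Y$ be a closed one-manifold having odd intersection with some closed oriented surface. The instanton homology $I_*(Y)_w$ is the homology of a finitely generated free chain complex over $\Z$. Up to isomorphism, it depends only on $Y$ and on the class of $w$ modulo $2$. After inverting $2$, it carries commuting operators $\mu(\pt)$ and $\mu(S)$, the latter linear in $[S]\in H_2(Y)$. We normalize them as in \cite[Section 7]{KM}.

Let $k$ be $\C$ or $\F_p$, with $p$ odd. If $R\subset Y$ is a connected surface of genus $g\geq 2$ with $w\cdot R$ odd, we write $I(Y|R;k)_w$ for the simultaneous generalized eigenspace of $(\mu(R),\mu(\pt))$ in $I_*(Y;k)_w$ with eigenvalues $(2g-2,2)$. We will use the following results.

\begin{itemize}
\item[(I1)] Over $\C$, the eigenvalues of $\mu(\pt)$ are among $\pm2$. On the generalized $2$-eigenspace, those of $\mu(R)$ are even integers of absolute value at most $2g-2$. If $S\subset Y$ is any connected surface of genus $g'\geq1$, the eigenvalues of $\mu(S)$ on $I(Y|R;\C)_w$ are even integers of absolute value at most $2g'-2$. See \cite[Section 7.1]{KM}, which is based on \cite{Munoz}.

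\item[(I2)] For $w=S^1\times\{\pt\}$, the space $I(S^1\times R\,|R;\C)_w$ is one-dimensional \cite[Proposition 7.4]{KM}.

\item[(I3)] Consider three Dehn fillings of a knot exterior, along slopes at pairwise distance one. Suppose that the exterior contains $w$ and a surface on which $w$ is odd. After adding to $w$ the core of one of the three solid tori, the three instanton groups form an exact triangle, with any coefficients. The maps are induced by two-handle cobordisms. Their cyclic order is determined by the slopes and the orientation. This is Floer's exact triangle; see \cite{BD} and \cite[Theorem 2.1]{Scaduto}.
\end{itemize}

The maps in (I3) commute with $\mu(\pt)$, and with $\mu(S)$ for $S$ in the exterior. By the composition law, the maps coming from disjoint knots commute with each other up to sign.

\subsection{Reduction modulo $p$}

\begin{lemma}\label{lem:reduce}
Let $p$ be odd. Fix some of the operators $\mu$, and an integer for each of them. The dimension of the corresponding simultaneous generalized eigenspace over $\F_p$ is at least its dimension over $\C$. Furthermore, if $p>2g$ and
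$$\dim I(Y|R;\F_p)_w>\dim I(Y|R;\C)_w,$$
then $I_*(Y)_w$ has $p$-torsion.
\end{lemma}

\begin{proof}
Let $L$ be the quotient of $I_*(Y;\Z_{(p)})_w$ by its torsion. The simultaneous eigenvalues on $L\otimes\F_p$, with multiplicity, are the reductions of those on $L\otimes\C$. By the universal coefficient theorem, $L\otimes\F_p$ is a subquotient of $I_*(Y;\F_p)_w$, compatibly with the operators. This proves the first claim. If there is no $p$-torsion, the subquotient is the whole space. If also $p>2g$, then by (I1) no other pair of eigenvalues of $(\mu(R),\mu(\pt))$ reduces to $(2g-2,2)$, and so the two dimensions agree.
\end{proof}

\begin{prop}\label{prop:excision}
Let $(Y_i,w_i,R_i)$, $i=1,2$, be as above, where both surfaces have genus $g$ and $w_i$ meets $R_i$ once. Cut $Y_i$ along $R_i$ and glue the two pieces to each other, using an orientation-preserving diffeomorphism $R_1\to R_2$ which matches the points of $w_1$ and $w_2$. Call the result $(Z,w,R)$. If $k=\C$, or if $k=\F_p$ with $p>2g$, then
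$$I(Z|R;k)_w\cong I(Y_1|R_1;k)_{w_1}\otimes I(Y_2|R_2;k)_{w_2}.$$
\end{prop}

\begin{proof}
Over $\C$ this is \cite[Theorem 7.7]{KM}. Let $k=\F_p$.

We first check that (I2) remains true. The critical set of the Chern--Simons functional on $S^1\times R$ is Morse--Bott. It consists of two copies of the moduli space $N_g$ of stable rank two bundles with fixed odd determinant. The Morse--Bott spectral sequence gives
$$\dim I_*(S^1\times R;\F_p)_w\leq 2\dim H_*(N_g;\F_p).$$
The homology of $N_g$ is torsion-free \cite[Section 9]{AB}, and over $\C$ the same inequality is an equality \cite{DS}, \cite{Munoz}. Hence $I_*(S^1\times R)_w$ has no $p$-torsion. By Lemma~\ref{lem:reduce}, the space $\ell=I(S^1\times R\,|R;\F_p)_w$ is a line.

The relative invariant of $D^2\times R$ is the unit for the pair-of-pants product on $I_*(S^1\times R;\F_p)_w$. This product is linear over the operators $\mu(R)$ and $\mu(\pt)$. Therefore the unit has a nonzero component in $\ell$. The same holds for the opposite orientation.

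The rest of the argument is that of \cite{KM}, and does not depend on the field. There are excision cobordisms from $Y_1\sqcup Y_2$ to $Z$ and back. Each of their two composites contains a copy of $S^1\times R$, and becomes a product cobordism if we cut along this copy and attach two copies of $D^2\times R$. On the eigenspaces in the statement, the map of the cut-open cobordism involves only $\ell$ and its dual at the two new ends. Gluing these ends back together is a nonzero functional on the tensor product of the two lines. By the previous paragraph, so is capping them off. Thus both composites are nonzero multiples of the identity. (The gluing formulas contain powers of $2$, which are units.)
\end{proof}

\subsection{Sutured manifolds}\label{sec:sutured}

In this subsection the coefficients are complex. Let $M$ be a balanced sutured manifold, possibly disconnected, with boundary regions $R_\pm$. Choose a connected oriented surface $T$ of positive genus whose boundary is identified with the sutures. Then $M\cup(T\times[0,1])$ has two boundary components $\bar R_\pm$, which we assume to have genus at least two. Glue them by a diffeomorphism matching $(t,1)$ with $(t,0)$, for some $t\in T$. The result is a \emph{closure} $(Y,R)$ of $M$. It contains a closed curve $\lambda$ coming from $\{t\}\times[0,1]$. We set
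$$s(M)=\dim I(Y|R;\C)_\lambda .$$

\begin{itemize}
\item[(S1)] The number $s(M)$ does not depend on the closure. It is unchanged if we add to $\lambda$ a curve on $R$, or if we decompose $M$ along a product disk. See \cite[Section 7.4]{KM} and \cite{BS}.

\item[(S2)] If $M$ is a union of balls, then $s(M)=1$ when each ball has a single suture, and $s(M)=0$ otherwise. Indeed, in the first case $M$ is a product, and in the second $R$ is compressible, so that (I1) applies.

\item[(S3)] If $D\subset M$ is a disk meeting the sutures in four points, and $M_\pm$ are obtained by decomposing along $\pm D$, then $s(M)=s(M_+)+s(M_-)$. See \cite[Section 4]{Li} and \cite{BLY}.

\item[(S4)] Let $D\subset M$ be a union of disjoint oriented disks, each meeting the sutures. Suppose that $D$ extends to a closed oriented surface $S\subset Y$ by adding vertical strips over disjoint arcs in $T$, where the complement of the arcs is connected and has positive genus. Then $Y$, together with the oriented double-curve sum of $R$ and $S$, is a closure of the manifold obtained by decomposing $M$ along $D$. This is the observation behind the decomposition theorem; see \cite[Propositions 6.9 and 7.11]{KM} and \cite[Section 4]{Li}.
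\end{itemize}

All our sutured manifolds in Section~\ref{sec:diagrams} will be unions of handlebodies. For these, $M\cup(T\times[0,1])$ is a handlebody with one two-handle attached, so each of its one-cycles is homologous into $\bar R_+\cup\bar R_-$. By (S1), we may add any such cycle to $\lambda$ without changing the dimension.

\section{Polygonal diagrams for two-handle additions}
\label{sec:diagrams}

Fix a finite simple graph $G$ with vertex set $V$ and edge set $E$. A subset of $V$ is \emph{independent} if it spans no edge. For each $\eta\in\{0,1,*\}^V$ we will construct a closed three-manifold $Y_\eta$, and a summand $H_k(\eta)$ of its instanton homology with coefficients in $k$. We then compute $H_\C(\eta)$ when $\eta$ has at most one entry $*$.

Recall from \cite{Juhasz} that a surface with boundary $\Sigma$, carrying alpha and beta curves, determines a sutured manifold. One attaches two-handles to $\Sigma\times[0,1]$ along the alpha curves on the bottom and along the beta curves on the top. The sutures are $\partial\Sigma$, the bottom boundary is $R_-$, and the top boundary is $R_+$. The regions touching $\partial\Sigma$ play the role of the punctured regions of \cite{LMW}.

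\subsection{The manifolds associated to a graph}

\subsection*{Step 1. The polygons}
The \emph{labels} at a vertex $v$ are the edges $e_1,\dots,e_d$ containing $v$, together with two symbols $v'$ and $v$. Order them cyclically as $v',v,e_1,\dots,e_d$.

Let $P_v$ be an oriented polygon with two consecutive sides for each label $l$, marked $\beta_l$ and $\alpha_l$ in this order. Denote the corner between them by $p_l$. The remaining corners lie between $\alpha_l$ and $\beta_{l^+}$, where $l^+$ is the next label. We call them the \emph{private corners} of $P_v$. Next, break the side $\beta_v$ in two by introducing one more corner $r_v$. Mark the half ending at $p_v$ by $\beta_v^0$, and the other half by $\beta_v^1$.

For each edge $e=uv$, place $P_u$ and $P_v$ as opposite quadrants of a crossing at $p_e$. The two sides marked $\alpha_e$ then form a single arc, and so do the two sides marked $\beta_e$.

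\subsection*{Step 2. The diagram}
Extend all the marked arcs slightly past their endpoints, so that every corner becomes a transverse crossing. Complete each of them to a circle by a new \emph{closing arc}, disjoint from everything else. Thicken the circles to annuli, in such a way that their union with the polygons is an oriented surface $\Sigma$. The $P_v$ are then the only regions which do not touch $\partial\Sigma$.

The circles $\beta_v^0$ and $\beta_v^1$ meet once, at $r_v$. Let $\beta_v^*$ be the circle obtained by the smoothing at $r_v$ which rounds off the corner of $P_v$. For $\eta\in\{0,1,*\}^V$, let $M_\eta$ be the sutured manifold given by all the alpha circles and by the beta circles $\beta_e$, $\beta_{v'}$ and $\beta_v^{\eta_v}$.

Each $M_\eta$ is balanced. It is a union of handlebodies, since an arc across a closing arc gives a disk in $\Sigma\times[0,1]$ which cancels the corresponding two-handle.

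The three circles $\beta_v^1,\beta_v^0,\beta_v^*$ lie in a punctured torus, and have pairwise intersection number $\pm1$. Hence the $M_\eta$ are Dehn fillings of one manifold, which has a boundary torus for each $v$, and the three slopes on each torus are at pairwise distance one. The oriented local picture is the same at all vertices. After reversing the orientation of $\Sigma$ if necessary, we may assume that the maps in (I3) run in the order $1\to0\to*\to1$.

\begin{remark}
The handle addition $1\to0$ at $v$ is described by a triple diagram containing the polygon $P_v$. As with the triangles of \cite{LMW}, one expects this polygon to trade its private corners for its corners $p_l$. Two adjacent polygons cannot both have all their private corners occupied, because they share curves. This suggests that the handle deletes $v$ from an independent set, which is what Proposition~\ref{prop:compute} will confirm.
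\end{remark}

\subsection*{Step 3. A disk for each edge}
Let $e=uv$. Choose a properly embedded arc $a\subset\Sigma$ which cuts off the corner $p_e$ of $P_v$, crossing $\alpha_e$ and $\beta_e$ once each. Choose short properly embedded arcs $a'$ and $a''$ across the closing arcs of $\alpha_e$ and $\beta_e$. Join $a\times[0,1]$ to $a'\times[0,1]$ by a band across the two-handle of $\alpha_e$, and to $a''\times[0,1]$ by a band across the two-handle of $\beta_e$.

The result is a disk $D_e$ meeting the sutures in six points. Sliding $a$ across $p_e$ shows that, up to isotopy, we get the same disk if we use $P_u$ in place of $P_v$. The disks $D_e$ are disjoint from each other and from the filling solid tori. Orient them arbitrarily.

\subsection*{Step 4. A common closure}
We close up all the disks at once, by the method of \cite{KM} and \cite{Li}. Number the six suture points of $D_e$ in their order along $\partial D_e$, and pair them as $(14)(25)(36)$. To a collar of $\partial\Sigma$ attach one band for each pair, containing an arc which joins the two points. To the new boundary of this surface glue a connected surface of genus one. We obtain an oriented surface $T$ with $\partial T=\partial\Sigma$, in which the complement of the arcs is connected and contains a once-punctured torus $T_1$. Take $t\in T_1$.

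Add to $D_e$ the vertical strips over its three arcs. Paired points have opposite signs, so the resulting surface is oriented. Its Euler characteristic is $-2$. The arcs of $\partial D_e$ in $R_\pm$ pair the points as $(12)(34)(56)$ and $(23)(45)(61)$. It follows that the surface has exactly one boundary circle $c_e^\pm$ on each of $\bar R_\pm$.

Both systems $\{c_e^+\}$ and $\{c_e^-\}$ have connected complement. We can therefore choose the gluing diffeomorphism so that it takes $c_e^+$ to $c_e^-$, respecting the co-orientations, for every $e$. This gives closures $(Y_\eta,R)$ of the $M_\eta$, in which $D_e$ extends to a closed oriented surface $S_e$ of genus two. None of these choices depends on $\eta$. The surfaces $\Sigma$ and $T$ were built from $O(|V|+|E|)$ disks and bands, so the genus of $R$ satisfies
\begin{equation}\label{eq:genus}
g\leq C\,(|V|+|E|)
\end{equation}
for a universal constant $C$.

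Let $\xi$ be a nonseparating curve in $T_1\times\{1/2\}$. Let $w_\eta$ be the union of $\lambda$, $\xi$, and the cores of those filling solid tori prescribed by (I3). We drop $w_\eta$ from the notation, and define
$$H_k(\eta)\subset I(Y_\eta|R;k)$$
to be the simultaneous generalized kernel of the operators $\mu(S_e)$, $e\in E$. By (I3), varying one coordinate gives an exact triangle
\begin{equation}\label{eq:triangle}
H_k(\dots1\dots)\longrightarrow H_k(\dots0\dots)\longrightarrow H_k(\dots*\dots)\longrightarrow H_k(\dots1\dots).
\end{equation}
The maps for different coordinates commute up to sign.

\subsection{The two-handle maps}

\begin{prop}\label{prop:compute}
Let $\sigma=\eta^{-1}(1)$.
\begin{enumerate}
\item[(a)] If $\eta$ has no entry $*$, then $H_\C(\eta)$ is one-dimensional when $\sigma$ is independent, and zero otherwise.
\item[(b)] If $\eta$ has a single entry $*$, at $v$, and $\sigma\cup\{v\}$ is independent, then $H_\C(\eta)=0$.
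\end{enumerate}
\end{prop}

\begin{proof}
We treat the two cases together until the last step. When $\eta_u\neq*$, one side of $P_u$ is missing from the diagram of $M_\eta$, so $P_u$ is part of a region touching $\partial\Sigma$. The unused closing arcs contribute only product handles, which we may cut by (S1). Thus we can regard $\Sigma$ as a regular neighborhood of the curves in use, together with $P_v$ in case (b). Call a crossing \emph{free} unless we are in case (b) and it is a corner of $P_v$.

\smallskip
\emph{Cutting into balls.} Let $q$ be a free crossing. Take arcs across the alpha curve on both sides of $q$, and join the vertical rectangles over them by a band across the two-handle. This gives a disk $D_q^\alpha$ meeting the sutures four times. Define $D_q^\beta$ in the same way from the beta curve.

These disks cut $M_\eta$ into balls. There is a ball for each free crossing, lying between $D_q^\alpha$ and $D_q^\beta$, and there is a ball for each curve. The exception is that, in case (b), the polygon $P_v$ and all the curves along its sides form a single ball $B$.

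Orient the disks in some way and decompose along all of them. Call $D_q^\alpha$ \emph{occupied} if its copy on the side away from $q$ becomes part of $R_-$. Call $D_q^\beta$ \emph{occupied} if its copy on the side away from $q$ becomes part of $R_+$. We now determine when each ball has a single suture.

The ball of a crossing is a cylinder with four parallel sutures running between its ends. It acquires a single suture exactly when its ends get opposite signs. This means that $D_q^\alpha$ and $D_q^\beta$ are both occupied or both unoccupied. Hence only those orientations matter which come from a function
$$\omega:\{\text{free crossings}\}\to\{0,1\},$$
where $1$ stands for occupied.

On the ball of an alpha curve, $R_-$ initially consists of the two faces of the two-handle. Between them runs a cyclic chain, made alternately of rectangles in $R_+$ and of disks $D_q^\alpha$. If $j$ of these disks are occupied, then $R_+$ becomes an annulus for $j=0$, and $j$ disks for $j>0$. So there is a single suture exactly when $j=1$. The same holds for beta curves.

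Finally, suppose that all the disks adjacent to $B$ are unoccupied. Then $B$ is the sutured manifold of the diagram consisting only of $P_v$ and the curves along its sides. Each corner of $P_v$ has three other quadrants: one across the alpha side, one across the beta side, and the opposite one. A boundary circle of the surface stays on one side of a curve as it travels from a corner to the next, and so it visits quadrants of only one of these three kinds. Thus $B$ has at least three sutures.

Set $s(\omega)=1$ if every ball has a single suture, and $s(\omega)=0$ otherwise. By (S2) and (S3), if we decompose $M_\eta$ along only some of the disks, the resulting manifold has invariant $\sum s(\omega)$. Here the sum is over all $\omega$ compatible with the chosen orientations.

\smallskip
\emph{Identifying the eigenspaces.} For each edge $e$, choose an endpoint $u$ with $\eta_u\neq*$, and draw $D_e$ using $P_u$. Let $q_e$ and $q_e'$ be the private corners of $P_u$ on $\alpha_e$ and $\beta_e$, respectively. Both are free. Define
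$$f_e(\omega)=\omega(q_e)-\omega(q'_e)\in\{-1,0,1\}.$$
Since $P_u$ is open to $\partial\Sigma$, we can join the middle of the arc $a$ from Step 3 to $\partial\Sigma$ by an arc missing all the curves. These arcs can be chosen disjoint for different edges. After decomposing along $\pm D_e$, the vertical rectangle over such an arc is a product disk. Decomposing along it as well splits $a$ in two, and the total effect is a decomposition along $D^\alpha_{q_e}$ and $D^\beta_{q'_e}$.

The sides of these two disks facing away from $q_e$ and $q_e'$ lie on the same side of $D_e$, namely the side of $p_e$. They therefore get the same sign, and so exactly one of the two disks is occupied. In other words, the two orientations of $D_e$ impose the two conditions $f_e=1$ and $f_e=-1$. Changing the sign of $f_e$ if necessary, we may assume that $\pm D_e$ imposes $f_e=\pm1$.

By (I1), the eigenvalues of $\mu(S_e)$ on $I(Y_\eta|R;\C)$ lie in $\{-2,0,2\}$. For $j\in\{-1,0,1\}^E$, let $d(j)$ be the dimension of the simultaneous generalized eigenspace with eigenvalues $2j_e$. Given $F\subset E$ and $\epsilon\in\{\pm1\}^F$, let $R'$ be the double-curve sum of $R$ and the surfaces $\epsilon_eS_e$, $e\in F$. It has genus $g+|F|$, and $w_\eta\cdot R'$ is odd. By (I1), on $I(Y_\eta|R';\C)$ each of the operators $\mu(R)$ and $\epsilon_e\mu(S_e)$ must have its largest possible eigenvalue. Combining this with (S4) and the discussion above, we get
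$$\sum_{j|_F=\epsilon}d(j)=\dim I(Y_\eta|R';\C)=\sum_{f(\omega)|_F=\epsilon}s(\omega).$$
Multiply by $(-1)^{|F|}$ and sum over all $F$ and $\epsilon$. All the terms with $j\neq0$ or $f(\omega)\neq0$ cancel, leaving
\begin{equation}\label{eq:count}
\dim H_\C(\eta)=d(0)=\sum_{f(\omega)=0}s(\omega).
\end{equation}

\smallskip
\emph{The count.} Suppose that $f(\omega)=0$ and $s(\omega)=1$. Then each curve not belonging to $B$ has exactly one occupied crossing. We claim that if $\eta_u\neq*$, then $\omega=\eta_u$ at every private corner of $P_u$ present in the diagram.

If $\eta_u=1$, the curves $\beta_u^1$ and $\alpha_u$ each have only one crossing, a private corner, which must be occupied. The first of these lies on $\alpha_{u'}$. Hence $p_{u'}$ is unoccupied, and the private corner on $\beta_{u'}$ is occupied. If $\eta_u=0$, the only crossings of $\beta_u^0$ and $\alpha_{u'}$ are $p_u$ and $p_{u'}$. These are occupied, so the private corners on $\alpha_u$ and $\beta_{u'}$ are not.

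It remains to see that, for each edge $e$ at $u$, the function $\omega$ agrees on the private corners of $P_u$ lying on $\alpha_e$ and $\beta_e$. If $u$ is the chosen endpoint of $e$, this is the equation $f_e=0$. If not, then neither endpoint is marked $*$. Each of $\alpha_e$ and $\beta_e$ then has one occupied crossing among $p_e$ and its two private corners, so agreement at one endpoint implies agreement at the other. This proves the claim.

In case (a), the condition on the curves of an edge $e=u_1u_2$ now reads $\eta_{u_1}+\eta_{u_2}+\omega(p_e)=1$. Thus \eqref{eq:count} has exactly one nonzero term if $\sigma$ is independent, and none otherwise.

In case (b), the disks adjacent to $B$ belong to private corners of neighbors $u$ of $v$. All these have $\eta_u=0$, so the disks are unoccupied. Then $B$ has several sutures, contradicting $s(\omega)=1$. Hence the sum \eqref{eq:count} vanishes.
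\end{proof}

\section{Producing torsion}
\label{sec:torsion}

Let $X$ be a finite connected simplicial complex of dimension two. From now on $V$ is the set of nonempty simplices of $X$, and two simplices are adjacent in $G$ if neither is a face of the other. The independent sets are then the chains of simplices.

\subsection{Recovering the homology of $X$}

The exact triangles \eqref{eq:triangle} determine the group at $(*,\dots,*)$, without any information at the chain level.

\begin{prop}\label{prop:homology}
Suppose that the conclusions of Proposition~\ref{prop:compute} hold for the spaces $H_k(\eta)$. Then
$$\dim H_k(*,\dots,*)=\dim H_1(X;k)+\dim H_2(X;k).$$
\end{prop}

\begin{proof}
Write $H(\sigma;A)$ for $H_k(\eta)$, where $\sigma=\eta^{-1}(1)$ and $A=\eta^{-1}(*)$. Induction on $|A|$, using \eqref{eq:triangle}, gives two facts:
\begin{enumerate}
\item[(i)] $H(\sigma;A)=0$ if $\sigma$ is not a chain;
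\item[(ii)] $H(\sigma;A\cup\{v\})=0$ if $\sigma$ and $A$ consist of proper faces of $v$.
\end{enumerate}
For a subcomplex $Z\subset X$, viewed as a set of simplices, put $H(Z)=H(\emptyset;Z)$. Thus $H(\emptyset)\cong k$. Inclusions of subcomplexes induce maps, well defined up to sign.

Suppose that $Z\cup\{v\}$ is obtained from $Z$ by attaching a simplex $v$. The only simplices of $Z$ comparable with $v$ are those of $\partial v$. By (i) and (ii), respectively, both maps
$$H(\{v\};Z)\longleftarrow H(\{v\};\partial v)\longrightarrow H(\partial v)$$
are isomorphisms. So \eqref{eq:triangle} becomes an exact triangle
\begin{equation}\label{eq:attach}
H(\partial v)\longrightarrow H(Z)\longrightarrow H(Z\cup\{v\})\stackrel{\delta_v}{\longrightarrow}H(\partial v).
\end{equation}
Up to sign, the first two maps are induced by inclusions, and $\delta_v$ is natural in $Z$.

We first consider graphs. By (ii), $H$ vanishes on a single vertex. Consequently, if $e$ is a one-simplex and $x$ is one of its ends, then $\delta_x:H(\partial e)\to k$ is an isomorphism.

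Suppose that we attach to $Z$ a new vertex $x$, and then a one-simplex $e$ joining $x$ to $Z$. By naturality, the composite $H(\partial e)\to H(Z\cup\{x\})\to k$ is an isomorphism. Two applications of \eqref{eq:attach} show that $H(Z)\to H(Z\cup\{x,e\})$ is an isomorphism. In particular, $H$ vanishes on trees.

If instead both ends of $e$ lie in a connected graph $Z$, then the first map of \eqref{eq:attach} factors through a tree. We get an exact sequence
$$0\to H(Z)\to H(Z\cup\{e\})\stackrel{\delta_e}{\longrightarrow}k\to0.$$
Thus $\dim H(Z)=b_1(Z)$ for connected graphs, and inclusions of connected graphs induce injections.

Let $\Gamma$ be the one-skeleton of $X$, and let $V_1$ be its set of one-simplices. Consider the map
$$\delta=(\delta_e):H(\Gamma)\to k^{V_1}.$$
If $\delta(y)$ is supported on a forest, then $y=0$. Indeed, by removing one at a time the edges outside a spanning tree containing the forest, we see that $y$ comes from that tree. On the other hand, a simple cycle $c$ determines a line $L_c\subset H(\Gamma)$, the image of $H(c)$. By exactness and naturality, $\delta_e$ is nonzero on $L_c$ precisely when $e\in c$.

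Therefore $\delta$ is injective, and the minimal supports of the nonzero vectors in its image are exactly the simple cycles. In other words, the images of the standard basis vectors in $k^{V_1}/\delta(H(\Gamma))$ represent the cycle matroid of $\Gamma$. A theorem of Brylawski and Lucas says that a representation of a binary matroid over any field is unique, up to a linear isomorphism and a rescaling of the vectors; see \cite[Section 6.6]{Oxley}. Cycle matroids are binary. So, after rescaling the coordinates, $\delta$ identifies $H(\Gamma)$ with the cycle space $H_1(\Gamma;k)$, and $L_c$ with the span of $c$.

Now attach the two-simplices $v$ one at a time. By \eqref{eq:attach}, at each stage the kernel of the map from $H(\Gamma)$ is the span of the lines $L_{\partial v}$ used so far. The dimension of $H$ goes up by one if the new line lies in the span of the earlier ones, and goes down by one otherwise. The number $\dim H_1+\dim H_2$ changes by the same rule.
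\end{proof}

\begin{corollary}\label{cor:jump}
Let $p$ be an odd prime such that $H_1(X;\Z)$ has $p$-torsion. Then, for some $\eta$,
\begin{equation}\label{eq:jump}
\dim I(Y_\eta|R;\F_p)>\dim I(Y_\eta|R;\C).
\end{equation}
\end{corollary}

\begin{proof}
Suppose not. For each $\eta$, the space $I(Y_\eta|R;\C)$ is the sum of the generalized eigenspaces of the $\mu(S_e)$ indexed by $\{-2,0,2\}^E$. These indices remain distinct modulo $p$. By Lemma~\ref{lem:reduce}, none of the eigenspaces becomes smaller over $\F_p$, so none can become larger. Hence $\dim H_{\F_p}(\eta)=\dim H_\C(\eta)$ for all $\eta$.

In particular, Proposition~\ref{prop:homology} applies to both fields, and gives the same answer for both. This contradicts the universal coefficient theorem for $X$.
\end{proof}

\subsection{Embedding in the three-sphere}

\begin{lemma}\label{lem:embed}
Let $N$ be a sutured handlebody with a single suture, and with $R_\pm$ of the same genus $h\geq1$. There is an embedding $N\subset S^3$ whose exterior $N'$, with the same suture, has $s(N')\neq0$.
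\end{lemma}

\begin{proof}
We use rational coefficients. Start with any embedding. Let $\Lambda$ and $\Lambda'$ be the kernels of the maps from
$$H_1(\partial N)=H_1(R_+)\oplus H_1(R_-)$$
to $H_1(N)$ and $H_1(N')$. These are complementary Lagrangian subspaces. Taking $\Lambda'$ as the origin, we identify the Lagrangians transverse to $\Lambda$ with the symmetric $2h\times2h$ matrices.

Precomposing the embedding with a twist along a disk $D\subset N$ changes $\Lambda'$ by the transvection along $[\partial D]$. Using a complete system of meridian disks and their pairwise band sums, we reach every integral symmetric matrix. These form a Zariski dense set in the Lagrangian Grassmannian.

Transversality to $H_1(R_-)$ is a Zariski open condition. It holds for the graph of an anti-symplectic isomorphism $H_1(R_+)\to H_1(R_-)$. Hence it holds for $\Lambda'$, for a suitable embedding. Then $H_1(R_-)\to H_1(N')$ is an isomorphism, and $N'$ is a rational homology product.

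The manifold $N'$ is irreducible, because $N$ is connected. An irreducible rational homology product is taut \cite{FK}, and taut balanced sutured manifolds have $s\neq0$ \cite[Theorem 7.12]{KM}.
\end{proof}

\subsection{Conclusion of the argument}

We need two more facts, which relate the groups in the introduction to those of Section~\ref{sec:prelim}. Let $K\subset S^3$ be a knot.

First, let $Z_K$ be obtained by gluing $T_1\times S^1$ to the exterior of $K$, so that $\partial T_1$ is a longitude and $S^1$ is a meridian. Let $\xi\subset T_1$ be a nonseparating curve. Kronheimer and Mrowka show, by excision along tori, that $I_*(Z_K)_\xi$ consists of two copies of $I^\natural(K)$; see \cite[Section 5]{KMunknot}. We need this only after inverting $2$. A Dehn twist in the $S^1$ direction, along a vertical torus meeting $\xi$ once, takes the class of $\xi$ to that of $\xi\cup(\{t\}\times S^1)$. So we may use the latter one-manifold instead.

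Second, since $I_*(S^3)=0$, Floer's exact triangle for homology spheres \cite{BD} gives
$$I_*(S^3_{+1}(J))\cong I_*(S^3_0(J))_m$$
for every knot $J$, where $m$ is a meridian.

\begin{theorem}\label{thm:main}
There is a number $p_0$ with the following property. For every prime $p\geq p_0$ there is a knot $K\subset S^3$ such that both $I^\natural(K)$ and $I_*\bigl(S^3_{+1}(K\#T_{2,3})\bigr)$ contain an element of order $p$.
\end{theorem}

\begin{proof}
Write $p=\sum_{i=0}^r b_i2^i$ in base two. The presentation
$$\bigl\langle x_0,\dots,x_r\ \big|\ x_{i+1}=x_i^2\ \ (0\leq i<r),\quad x_0^{b_0}\cdots x_r^{b_r}=1\bigr\rangle$$
of $\Z/p$ has total length $O(\log p)$. Triangulating its presentation complex gives a simplicial complex $X$ with $O(\log p)$ simplices and $H_1(X;\Z)=\Z/p$. By \eqref{eq:genus}, we have $g=O(\log^2p)$. Choose $p_0$ so that $p>2g$ whenever $p\geq p_0$.

Take $\eta$ as in Corollary~\ref{cor:jump}, and let
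$$N=M_\eta\cup\bigl((T\setminus\operatorname{int}T_1)\times[0,1]\bigr).$$
This is obtained from $M_\eta$ by adding product one-handles, so it is a handlebody. Its only suture is $\partial T_1$. Embed $N$ in $S^3$ as in Lemma~\ref{lem:embed}, and let $K$ be the suture. The surfaces $R_\pm(N)$ are disjoint Seifert surfaces for $K$, and they cut its exterior into $N$ and $N'$.

Let $Z$ be either $Z_K$ or $S^3_0(K\#T_{2,3})$. In both cases, $Z$ is the union of the exterior of $K$ and a $T_1$-bundle over the circle, whose fibers cap off the longitudes of $K$. The bundle is trivial in the first case, and is the trefoil exterior in the second. Capping off the two Seifert surfaces gives two surfaces of genus $g$, which cut $Z$ into
$$N\cup(T_1\times[0,1])\qquad\text{and}\qquad N'\cup(T_1\times[0,1]).$$
The first piece is $Y_\eta$ cut along $R$. Thus $Z$ is obtained by the operation of Proposition~\ref{prop:excision} from $Y_\eta$ and a closure $Y'$ of $N'$. For $k=\C$ and for $k=\F_p$, we get
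$$\dim I(Z|R;k)_w=\dim I(Y_\eta|R;k)\cdot\dim I(Y'|R;k)_\lambda.$$
The second factor is nonzero over $\C$, and by Lemma~\ref{lem:reduce} it is at least as large over $\F_p$. The first factor is strictly larger over $\F_p$, by \eqref{eq:jump}. Lemma~\ref{lem:reduce} now shows that $I_*(Z)_w$ has $p$-torsion.

It remains to identify $w$. It consists of a section of the $T_1$-bundle, the curve $\xi$, and some curves in the interior of $N$. The last of these miss a Seifert surface, so they are null-homologous in the exterior of $K$. Hence, for $Z=Z_K$, the class of $w$ is that of $\xi\cup(\{t\}\times S^1)$. For the zero-surgery, $w$ meets $R$ once, so it is homologous modulo $2$ to a meridian. The two facts recalled above complete the proof.
\end{proof}

\section{An example}
\label{sec:example}

The smallest case in which two polygons interact is the graph with a single edge $e=uv$. Each of $P_u$ and $P_v$ is a heptagon, and they share the corner $p_e$. There is one disk $D_e$ and one genus two surface $S_e$. Proposition~\ref{prop:compute} gives
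$$H_\C(0,0)\cong H_\C(1,0)\cong H_\C(0,1)\cong\C,\qquad H_\C(1,1)=H_\C(*,0)=H_\C(0,*)=0.$$
In particular, both two-handle maps into $H_\C(0,0)$ are isomorphisms. The triangles \eqref{eq:triangle} then give
$$H_\C(*,*)\cong H_\C(*,1)\cong H_\C(0,1)\cong\C.$$
This is the reduced homology of two points, the simplicial complex formed by the independent sets of the graph.

\end{document}
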